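\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Zu}{\widehat{\Z}^{\times}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Diag}{Diag}

\title{Christol's conjecture for hypergeometric series\\ of height three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Christol's conjecture holds for the irreducible series ${}_pF_{p-1}$ of height at most three, of all orders $p$, with at most finitely many exceptions up to integer shifts of the parameters and substitutions $n\mapsto gn$ in the coefficients. It follows that the conjecture holds for all but finitely many irreducible ${}_4F_3$, parameters being counted modulo $\Z$, and for all but finitely many primitive integral factorial ratios of height three. For any height $h$, we show that an irreducible series lying in a globally bounded family with $h-2$ parameters is the diagonal of a rational function in $h+1$ variables, the least possible number.
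\end{abstract}

\noindent{\bf AMS Classification scheme numbers}: 33C20, 33C70, 14D07, 13F25

\section{Introduction}

Many generating series in combinatorics and in statistical physics are diagonals of rational functions. Such a series $f\in\Q[[x]]$ is always
\begin{itemize}
\item \emph{D-finite}: it satisfies a nonzero linear differential equation over $\Q(x)$;
\item \emph{globally bounded}: it converges near $0$, and $d\,f(cx)\in\Z[[x]]$ for some integers $c,d\ge1$.
\end{itemize}
Christol conjectured the converse~\cite{Chr87,Chr90}. The usual test cases are the hypergeometric series, for which he gave a criterion of global boundedness.

Abdelaziz, Koutschan and Maillard~\cite{AKM} computed the diagonal of $(1-x-y)^{r}/(1-x-y-z)$. They thereby settled two cases from the list in~\cite{Big}:
\begin{equation}\label{akm}
{}_3F_2([2/9,5/9,8/9],[2/3,1],x),\qquad {}_3F_2([1/9,4/9,7/9],[1/3,1],x).
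\end{equation}
Bostan and Yurkevich~\cite{BY} extended this identity to products of powers of the forms $1-x_1-\dots-x_k$. These results concern explicit families, which miss Christol's own example ${}_3F_2([1/9,4/9,5/9],[1/3,1],x)$; see~\cite[Question 2.5]{BCR}. In the opposite direction, Harder and Kramer-Miller~\cite{HKM} proved that a series of height $h$ needs at least $h+1$ variables.

The three series just named have height two. Rodriguez Villegas~\cite{RV} showed, for factorial ratios, that integrality in height $h$ leads to Hodge structures of weight $h-1$. In height two these belong to abelian varieties. From height three on, no general theorem produces varieties of dimension $h-1$ from such Hodge structures.

In this paper we get past this obstacle by turning parameters into variables: each new variable lowers the weight by one. A classical identity of MacMahon illustrates the effect. The sequence $\binom{2n}{n}^3$ has height three, yet
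\[
\sum_{m,n\ge0}\binom{m+n}{n}^3x^my^n=\frac1{1-x-y}\;{}_2F_1\Bigl([\tfrac13,\tfrac23],[1],\frac{27xy}{(1-x-y)^3}\Bigr)
\]
is a period of an elliptic curve. We prove that $h-2$ parameters always bring the weight down to one. We then prove that in height three the required extra variable exists in all but finitely many cases.

\section{Recalls on diagonals and on hypergeometric series}

\subsection{Diagonals of algebraic and of rational functions}\label{sec:diag}

The diagonal of $R=\sum R_{i_1,\dots,i_k}x_1^{i_1}\cdots x_k^{i_k}$ is $\Diag(R)=\sum_nR_{n,\dots,n}x^n$. Rational functions are assumed regular at the origin. Their diagonals are stable under the Hadamard (coefficientwise) product.

\emph{If $f\in\Q[[x]]$ is the diagonal of an algebraic series $G\in\C[[x_1,\dots,x_h]]$, then it is the diagonal of a rational function over $\Q$ in $h+1$ variables} (compare~\cite[\S3]{HKM}). Indeed, by~\cite[Theorem 6.2]{DL} there is a rational $R(x_1,\dots,x_h,y)$ with $G_{i_1,\dots,i_h}=R_{i_1,\dots,i_h,i_1+\dots+i_h}$. Average $R$ over $y\mapsto\zeta y$ with $\zeta^h=1$, and replace $y^h$ by $y$. This gives a rational function over $\C$ with diagonal $f$. Now specialize its coefficients to algebraic numbers and average over their conjugates.

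\subsection{Type, height and Christol's criterion}

We consider the series
\[
f(x)={}_pF_{p-1}([a_1,\dots,a_p],[b_1,\dots,b_{p-1}],x)=\sum_{n\ge0}\frac{(a_1)_n\cdots(a_p)_n}{(b_1)_n\cdots(b_p)_n}\,x^n,\qquad b_p=1,
\]
with parameters in $\Q\setminus\Z_{\le0}$. We always assume that $f$ is \emph{irreducible}: no $a_i-b_j$ is an integer. The \emph{height} $h$ is the number of integers among $b_1,\dots,b_p$, and we list these last. The \emph{type} of $f$ is
\[
\mu=\sum_i[a_i]-\sum_j[b_j]\in\Z[\Q/\Z].
\]
We view it as a function on $\Q/\Z$, so that $\mu(0)=-h$.

Put $\theta=x\,d/dx$ and $\cD=\C[x^{\pm1}]\langle\theta\rangle$. The operator $L=\prod(\theta+b_j-1)-x\prod(\theta+a_i)$ kills $f$, and $\cM=\cD/\cD L$ is a simple regular holonomic module~\cite[Ch.~3]{Katz}. The monodromy at $0$ has a single Jordan block for the eigenvalue $1$, of size $h$~\cite{BH}.

The group $\Zu$ acts on $\Q/\Z$ as the Galois group acts on roots of unity. For $\Delta\in\Zu$ and $0<\tau<1$ put
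\[
\xi_\Delta(\tau)=\sum_{0<\{\Delta c\}<\tau}\mu(c).
\]
Christol's criterion~\cite{Chr87} states that \emph{$f$ is globally bounded if and only if $\xi_\Delta\ge0$ for all $\Delta$}. Let $\psi(y)=\{y\}-1/2$ for $y\notin\Z$, and $\psi=0$ on $\Z$. Away from the jumps,
\begin{equation}\label{xi}
\xi_\Delta(\tau)=\frac h2+\sum_c\mu(c)\bigl(\psi(\Delta c-\tau)-\psi(\Delta c)\bigr).
\end{equation}
We extend $\xi_\Delta$ periodically. It equals $0$ just after $\tau=0$ and $h$ just before. Since $\psi$ is odd, $\xi_{-\Delta}(-\tau)=h-\xi_\Delta(\tau)$. So the criterion is equivalent to $0\le\xi_\Delta\le h$ for all $\Delta$.

If $\sum u_nx^n$ has type $\mu$, then $\sum u_{gn}x^n$ has type $c\mapsto\mu(gc)$. We call this a \emph{dilate} of $\mu$. A type is \emph{primitive} if it is not a dilate with $g\ge2$. Every type is a dilate of a primitive one. Dilation replaces $\xi_\Delta(\tau)$ by $\xi_\Delta(g\tau)$, so it affects neither the height nor global boundedness.

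\subsection{Families of unresolved examples}

The \emph{parameter point} of $f$ is $(a_1,\dots,a_p,b_1,\dots,b_{p-h})\in(\R/\Z)^{2p-h}$. A point of this torus is called irreducible if none of the $a_i$, $b_j$, $a_i-b_j$ is zero. A \emph{torsion coset} is a translate of a closed connected subgroup by a torsion point. We call it a \emph{globally bounded family} if it has irreducible torsion points and all of them satisfy Christol's criterion.

When the lower parameters are $1/2,1,\dots,1$, the criterion says that the numbers $\{\Delta a_i\}$ never all lie on the same side of $1/2$. Consider
\begin{align}
&{}_4F_3([s,2s,4s,-3s],[1/2,1,1],x), && 6s,\,8s\notin\Z,\label{ex1}\\
&{}_5F_4([s,2s,t,2t,-s-t],[1/2,1,1,1],x), && 4s,\,4t,\,2s+2t\notin\Z.\label{ex2}
\end{align}
If $\{s\},\{2s\},\{4s\}<1/2$, then $\{s\}<1/8$ and $\{-3s\}>1/2$. If $\{s\},\{2s\},\{t\},\{2t\}<1/2$, then $\{s\},\{t\}<1/4$ and $\{-s-t\}>1/2$. Changing signs deals with the other side of $1/2$. So these are globally bounded families, of heights three and four.

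The obvious Hadamard factorizations fail in general. Take $s=1/11$ in (\ref{ex1}). The four triples of upper parameters are sent above $1/2$ by $\Delta\equiv-1,-2,-3,-6\pmod{11}$, so no factor $(1-x)^{-a_i}$ has a globally bounded cofactor.

\section{The main results}

\begin{theorem}\label{thm1}
There is a finite set $\mathcal E$ of primitive types of height three with the following property. Let $f$ be an irreducible globally bounded hypergeometric series, of any order and of height $h\le3$. If the type of $f$ is not a dilate of an element of $\mathcal E$, then $f$ is the diagonal of a rational function in $h+1$ variables.
\end{theorem}

\begin{theorem}\label{thm2}
An irreducible hypergeometric series of height $h$ that belongs to a globally bounded family of dimension at least $h-2$ is the diagonal of a rational function in $h+1$ variables. For given $p$ and $h$, the parameter points of the remaining irreducible globally bounded series lie in finitely many torsion cosets of dimension at most $h-3$.
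\end{theorem}

By~\cite{HKM} the number of variables is optimal. Thus (\ref{ex1}) and (\ref{ex2}) are diagonals in four and five variables. No parameter is needed when $h\le2$, which covers (\ref{akm}) and Christol's example.

\begin{corollary}\label{cor}
{\rm(a)} Outside finitely many parameter sets modulo $\Z$, every irreducible globally bounded ${}_4F_3$ is the diagonal of a rational function.

{\rm(b)} Consider the integer sequences
\[
u_n=\frac{(c_1n)!\cdots(c_Kn)!}{(d_1n)!\cdots(d_{K+3}n)!},\qquad \sum c_i=\sum d_j,\quad c_i\ne d_j,\quad\gcd(c_1,\dots,d_{K+3})=1,
\]
where $K$ is arbitrary. For all but finitely many of them, $\sum u_nx^n$ is the diagonal of a rational function in four variables.
\end{corollary}

In the first subsection we reduce the problem to finding a variety of dimension $h$. In the next two we construct it. We then prove the theorems.

\subsection{From Picard--Fuchs equations to diagonals}

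The following is a form of Christol's theorem on solutions of maximal weight~\cite{Chr90}; see also~\cite[Ch.~IX]{Andre}. We give the proof in order to count the variables.

\begin{proposition}\label{propA}
Let $f$ have height $h\ge2$. Let $Y$ be a smooth complex variety of dimension $h$ with a dominant map to $\Gm$. If $\cM$ is generically a subquotient of a Gauss--Manin connection of this map, then $f$ is the diagonal of a rational function in $h+1$ variables.
\end{proposition}

\begin{proof}
Put $d=h-1$, and compactify the generic fibre by a normal crossing divisor. By the weight spectral sequence and semisimplicity~\cite{HodgeII}, $\cM$ is generically a direct summand of $H^j_{dR}(X)$ for some smooth projective $X$ over $\C(x)$ of dimension at most $d$. The size of a Jordan block of a local monodromy is at most the number of nonzero Hodge numbers~\cite{KatzMon}. Since $\cM$ has a block of size $d+1$, we get $j=\dim X=d$.

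Let $\omega\in H^d_{dR}(X)$ be the image of the generator of $\cM$. The map $\delta\mapsto\int_\delta\omega$ sends the homology of a fibre onto the solutions of $L$, and commutes with monodromy. Let $N$ be the logarithm of the unipotent part of the monodromy at $0$. The invariant solution $f$ spans the image of $N^d$ on the block of eigenvalue $1$. Hence $f=\int_\delta\omega$ for some $\delta$ in the image of $N^d$.

Take a semistable model of $X$ after a base change $x=t^e$. At a point where $d+1$ components of the special fibre meet, there are algebraic local coordinates with $t=x_0\cdots x_d$. The equations $|x_1|=\dots=|x_d|=\varepsilon$ define a vanishing torus in the nearby fibres. By the weight spectral sequence of the limit mixed Hodge structure~\cite{Steenbrink}, the classes in $H^d$ that vanish on all these tori form $W_{2d-1}$. This space is killed by $N^d$. Dually, $\delta$ is a linear combination of the tori.

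On an affine neighbourhood of such a point, $\omega$ is represented by a form $G\,\frac{dx_1}{x_1}\cdots\frac{dx_d}{x_d}$, where $G$ is an algebraic power series in $x_0,\dots,x_d$ divided by a power of $t$. Its integral over the torus is $(2\pi i)^d\Diag(G)(t)$. Adding up, we get $f(t^e)=\Diag(G)$ for one series $G$ of this kind.

Delete from $G$ the monomials having an exponent that is negative or not divisible by $e$. This does not change the diagonal. It preserves algebraicity, since it only involves extracting coefficients and averaging over roots of unity. Now replace each $x_i^e$ by $x_i$ and apply Section~\ref{sec:diag}.
\end{proof}

\subsection{Hypergeometric sheaves in several variables}

Write $\R^m_0$, $\Q^m_0$, $\Z^m_0$ for the vectors with coordinate sum zero. Call $y\in\R^m$ \emph{regular} if none of its coordinates is an integer, and put $\Psi(y)=\sum\psi(y_i)$. On the regular vectors with integer coordinate sum, $\Psi$ is locally constant. Let
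\[
P=\{z\in\mathbb P^{m-1}:\ z_1+\dots+z_m=0,\ z_1\cdots z_m\neq0\}.
\]
For $\beta\in\Q^m_0$, let $\cL_\beta$ be the local system of horizontal sections of $\mathcal O_Pz^\beta$. It depends only on $\beta$ modulo $\Z^m$. We use three known facts.

\begin{itemize}
\item[(A)] If $\beta$ is regular, $H^*(P,\cL_\beta)$ has dimension one and lies in degree $m-2$. It is an eigenspace in the cohomology of a Fermat hypersurface. It is pure of weight $m-2$, with Hodge type $(i,j)$ where $i=m/2-1-\Psi(\beta)$~\cite[\S7]{DelHC}.
\item[(B)] A perverse sheaf $\cN$ on an algebraic torus $T$ has Euler characteristic $\chi(\cN)\ge0$. For rank one local systems $\cL$ outside a proper Zariski closed set, $H^k(T,\cN\otimes\cL)=0$ for $k\ne0$. A simple $\cN$ has $\chi(\cN)=0$ if and only if, up to a shift and a rank one twist, it is pulled back from $T/T_1$ for a one-dimensional subtorus $T_1$~\cite{GL,LMW}. We then call $\cN$ \emph{negligible}.
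\item[(C)] If $\sum n_Z\Lambda_Z$ is the characteristic cycle of $\cN$, then $\chi(\cN)=\sum n_Zg_Z$. Here $n_Z\geq 0$, and $g_Z\ge0$ is the degree of the projection of the conormal variety $\Lambda_Z\subset T\times\mathrm{Lie}(T)^*$ to the second factor~\cite{FK}.
\end{itemize}

We need two consequences. First, \emph{if the support $Z$ of a simple $\cN$ has finite stabilizer in $T$, the generic rank of $\cN$ on $Z$ is at most $\chi(\cN)$}. By (C) it suffices to see that $g_Z>0$. Suppose that $\Lambda_Z$ projects onto a variety $S$ of smaller dimension. As $\Lambda_Z$ is Lagrangian, its fibre over a general $\eta\in S$ has the constant tangent space $(T_\eta S)^\perp\ne0$. Being algebraic, this fibre is a union of cosets of a subtorus. There are countably many subtori, so one of them serves for a Zariski dense set of $\eta$. It stabilizes $Z$, a contradiction.

Second, \emph{for a surjective homomorphism of tori $q$, the map $Rq_*$ on Grothendieck groups preserves the span of the negligible classes}. Let $\cN$ and $T_1$ be as in (B). If $T_1\subset\ker q$, the direct image of $\cN$ on $T/T_1$ already has class zero, because $\chi(T_1)=0$. Otherwise $Rq_*\cN$ is locally constant along the cosets of $q(T_1)$. So are its constituents, which therefore have $\chi=0$. Here the \emph{constituents} of a complex are the simple subquotients of its perverse cohomology sheaves.

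Let $V\subset\R^m_0$ be a nonzero rational subspace such that $\beta+V$ contains regular points. Let $T_V$ be the torus with character lattice $V\cap\Z^m$, and $\pi:P\to T_V$ the monomial map. For rational $v\in V$, the system $\cL_v$ comes from $T_V$, where we give it the same name. Twist $R\pi_*\cL_\beta[m-2]$ by a general $\cL_v$ and apply (A) and (B). We find that this complex has exactly one non-negligible constituent $\cH(\beta,V)$. It lies in degree $0$ and has $\chi=1$, and for general $v$
\begin{equation}\label{mellin}
H^0(T_V,\cH(\beta,V)\otimes\cL_v)\simeq H^{m-2}(P,\cL_{\beta+v}).
\end{equation}

All these objects are eigencomponents of complexified mixed Hodge modules~\cite{Saito}. The sheaf $\cH(\beta,V)$ is an isotypic component of a weight graded piece. So it underlies a polarizable pure Hodge module with complex coefficients, and (\ref{mellin}) respects the Hodge and weight filtrations.

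Let $0\ne V'\subset V$ be a rational subspace, with projection $q:T_V\to T_{V'}$. If $\beta+v+V'$ contains regular points, the second consequence above gives
\begin{equation}\label{push}
[Rq_*(\cH(\beta,V)\otimes\cL_v)]\equiv[\cH(\beta+v,V')]\quad\text{modulo negligible classes.}
\end{equation}

\begin{lemma}\label{support}
Suppose that for every nonzero rational subspace $V'\subset V$ there are regular points $y,y'\in\beta+V$ with
\begin{equation}\label{osc}
y'-y\in V',\qquad|\Psi(y')-\Psi(y)|\ge\dim V'.
\end{equation}
Then the support of $\cH=\cH(\beta,V)$ is all of $T_V$.
\end{lemma}

\begin{proof}
Suppose that the support $Z$ is smaller. The quotient of $T_V$ by the connected stabilizer of $Z$ is $q:T_V\to T_{V'}$ for some $V'\ne0$. The image $Z'$ of $Z$ has finite stabilizer and dimension $e<\dim V'$.

We claim that $\chi(q^{-1}(z),\cH)\ne0$ for general $z\in Z'$. Otherwise there is an affine open $U\subset T_{V'}$ meeting $Z'$ over which all these Euler characteristics vanish. Let $j$ be the inclusion of $q^{-1}(U)$. Then $Rj_*j^*\cH$ is perverse, has $\chi=0$, and contains $\cH$. This contradicts (B).

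Take $y,y'$ as in (\ref{osc}). After a small perturbation, both are rational and $y'-y$ is general in $V'$. By the claim, the class of $Rq_*(\cH\otimes\cL_{y-\beta})$ involves a simple sheaf with support $Z'$. This sheaf is not negligible, so by (\ref{push}) it is $\cH'=\cH(y,V')$. As $\chi(\cH')=1$, its generic rank is one.

On a smooth affine dense open subset $Z^\circ\subset Z'$ we thus have $\cH'=\mathcal R[e]$, where $\mathcal R$ is a polarized complex variation of Hodge structure of rank one. It is unitary, of a single type $(i_0,j_0)$. The sheaf $\cH'$ embeds in the direct image of $\mathcal R[e]$, which is perverse. For general $v'\in V'$, (B) and (\ref{mellin}) give an injection of mixed Hodge structures
\[
H^{m-2}(P,\cL_{y+v'})\hookrightarrow H^e(Z^\circ,\mathcal R\otimes\cL_{v'}).
\]
The right side is computed by a logarithmic de Rham complex in degrees $0,\dots,e$, so its Hodge filtration jumps only in $[i_0,i_0+e]$. Take $v'$ near $0$, and then $v'=y'-y$. By (A) we get $|\Psi(y')-\Psi(y)|\le e$, contradicting (\ref{osc}).
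\end{proof}

\subsection{From hypergeometric sheaves to families of curves}

For an integer $k\ne0$ and $a\in\Q$, put
\[
[k;a]=\mathrm{sgn}(k)\sum_{c\in\Q/\Z,\ kc=a}[c],
\]
and put $[0;a]=0$. This is the type of the factor $\Gamma(kn+a)$. A \emph{presentation} of $\mu$ is a pair $(\alpha,\gamma)\in\Q^m_0\times\Z^m_0$ such that the line $\alpha+\R\gamma$ contains regular points and
\[
\mu=\sum_i[\gamma_i;\alpha_i],\qquad\Psi(\Delta\alpha)=0\ \text{ for all }\Delta\in\Zu.
\]
Similar data are used in~\cite{Abd} to realize hypergeometric motives in toric hypersurfaces. Any expression of $\mu$ as a sum of $k$ nonzero terms $[\gamma_i;\alpha_i]$ gives a presentation with $m\le2k$: take $0\le\alpha_i<1$, and append a term $[0;-\alpha_i]$ for each $\alpha_i\ne0$. From (\ref{xi}) and the distribution relation for $\psi$ we get
\begin{equation}\label{xiPsi}
\xi_\Delta(\tau)=h/2+\Psi(\Delta\alpha-\tau\gamma).
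\end{equation}

\begin{lemma}\label{euler}
For a suitable $\lambda\in\C^*$, the direct image of $\cL_\alpha[m-2]$ under $x=\lambda z^{-\gamma}$ has exactly one non-negligible constituent, namely the de Rham complex of $\cM$.
\end{lemma}

\begin{proof}
We use the Mellin transform of Loeser and Sabbah~\cite{LS}. Put $s=\theta$. The exact functor $\C(s)\otimes_{\C[s]}-$ turns holonomic $\cD$-modules into difference modules, with $x^{-1}$ acting as the shift $s\mapsto s+1$. A simple module with $\C[s]$-torsion is of the form $\C[x^{\pm1}]x^c$. These are the negligible ones, and the functor kills them. Every other simple module embeds in its transform. A difference module of rank one contains at most one simple $\cD$-submodule, since any two nonzero $\C[s]$-submodules of it meet. So it suffices to compare transforms.

The transform of $\cM$ is the difference module of $\prod\Gamma(s+a_i)/\Gamma(s+b_i)$. The transform of the direct image of $\mathcal O_Pz^\alpha$ is the de Rham cohomology of $P$ over $\C(s)$, twisted by $\lambda^{-s}z^{\alpha+s\gamma}$. No exponent is an integer, so this cohomology has dimension one and lies in degree $m-2$. By Dirichlet's integral it is the difference module of $(\pm\lambda)^{-s}\prod\Gamma(\alpha_i+s\gamma_i)$. By Gauss's multiplication formula the two modules agree for a suitable $\lambda$.
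\end{proof}

The next proposition is the heart of the paper. The link it uses between integrality and the absence of interior lattice points appears, for factorial ratios, in~\cite{AS,RV}.

\begin{proposition}\label{propB}
Let $f$ have height $h\ge2$, and let $(\alpha,\gamma)$ be a presentation of its type. Suppose that $\gamma$ lies in a rational subspace $V\subset\R^m_0$ of dimension $h-1$ such that
\begin{itemize}
\item[\rm(i)] $|\Psi|\le h/2$ at the regular points of $\Delta\alpha+V$, for all $\Delta\in\Zu$;
\item[\rm(ii)] $\alpha+V$ satisfies the hypothesis of Lemma~\ref{support}.
\end{itemize}
Then $f$ is the diagonal of a rational function in $h+1$ variables.
\end{proposition}

\begin{proof}
By (\ref{xiPsi}), $\Psi(y)=-h/2$ at some regular $y\in\R^m_0$. Hence $k=(m-h)/2=\sum\{y_i\}$ is a positive integer. The general fibre $X$ of $\pi:P\to T_V$ is the hypersurface $\sum z_i=0$ in a translate of a torus of dimension $m-1-\dim V=2k$. Its Newton polytope $\Pi$ is the image of the standard simplex in $\R^m/V$. Its coefficients are general, so it is nondegenerate.

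Over a dense open set $U\subset T_V$ consider
\[
\mathcal W=\bigoplus_\beta W_{2k-1}R^{2k-1}\pi_*\cL_\beta,
\]
where $\beta$ runs over the conjugates $\Delta\alpha$ modulo $\Z^m$. The sum of the $\cL_\beta$ is defined over $\Z$ and has finite monodromy. So $\mathcal W$ is the complexification of a polarizable integral variation of Hodge structure of weight $2k-1$.

We bound its Hodge types by Batyrev's description of the lowest weight cohomology of a nondegenerate hypersurface~\cite{Bat}. We apply it on an isogenous torus where $\cL_\alpha$ becomes trivial, and take eigenspaces. It says that $\mathrm{Gr}_F^{2k-\nu}W_{2k-1}H^{2k-1}(X,\cL_\beta)$ is spanned by the residues of $z^y(\sum z_i)^{-\nu}$ times the invariant volume form, where $y\in(\beta+\Z^m+V)/V$ is interior to $\nu\Pi$. Such a point lifts to a vector with positive coordinates, which we can make regular by moving it slightly along $V$. Then (i) gives
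\[
\nu=\sum y_i\ \ge\ \sum\{y_i\}=m/2+\Psi(y)\ \ge\ k.
\]
Thus $F^{k+1}\mathcal W=0$. By Hodge symmetry, the only types in $\mathcal W$ are $(k,k-1)$ and $(k-1,k)$.

By~\cite[4.4.3]{HodgeII}, $\mathcal W$ is therefore a Tate twist of the $H^1$ of an abelian scheme over $U$. Cut the generic fibre by hyperplanes down to a curve. After shrinking $U$, the local system $\mathcal W$ is a summand of the $H^1$ of a smooth projective family of curves. Extend this family to a projective map $\varphi:Y\to T_V$ with $Y$ smooth. Then $\dim Y=h$.

By (ii) and Lemma~\ref{support}, $\cH=\cH(\alpha,V)$ is the intermediate extension of $\mathcal V[h-1]$, for a simple subquotient $\mathcal V$ of $R^{2k-1}\pi_*\cL_\alpha$ on $U$. Direct images $R(\cdot)_*$ do not lower weights. So the weight of $\cH$ is at least $m-2$ by construction, and at most $m-2$ by (\ref{mellin}) and (A). Hence $\mathcal V$ has weight $2k-1$ and is a summand of $\mathcal W$. By the decomposition theorem, $\cH$ is a direct summand of $R\varphi_*\C_Y[h]$.

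Since $\gamma\in V$, the map $\lambda z^{-\gamma}$ factors as $\rho\circ\pi$, where $\rho:T_V\to\Gm$ is a translate of a surjective homomorphism. The map $R\rho_*$ preserves negligible classes. So Lemma~\ref{euler} shows that the de Rham complex of $\cM$ is a constituent of $R\rho_*\cH$, and hence of $R(\rho\varphi)_*\C_Y$. Proposition~\ref{propA} now applies to $\rho\varphi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}

If $h=1$, the condition $0\le\xi_\Delta\le1$ is the interlacing condition of~\cite{BH}. Then $f$ is algebraic and Section~\ref{sec:diag} applies. So let $h\ge2$.

For $\sigma=(a_1,\dots,a_p,b_1,\dots,b_{p-h})\in\R^{2p-h}$, set $b_j=0$ for $j>p-h$ and put
\[
\iota(\sigma)=(a_1,\dots,a_p,\,-b_1,\dots,-b_p,\,-a_1,\dots,-a_p,\,b_1,\dots,b_{p-h}).
\]
Let $\gamma$ have $p$ entries $1$, then $p$ entries $-1$, then zeros. Let $\sigma_f$ lift the parameter point of $f$, and put $\alpha=\iota(\sigma_f)$. Then $(\alpha,\gamma)$ is a presentation. At regular points with $0<\tau<1$,
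\[
h/2+\Psi(\iota(\sigma)-\tau\gamma)=\xi(\sigma,\tau):=\#\{i:0<\{a_i\}<\tau\}-\#\{j:0<\{b_j\}<\tau\}.
\]
Choose a rational subspace $E$ of dimension $h-2$ in the direction of the family. We check the hypotheses of Proposition~\ref{propB} for $V=\R\gamma\oplus\iota(E)$.

The irreducible torsion points are dense in $\Delta\sigma_f+E$. They are conjugate to points of the family, so they satisfy $0\le\xi\le h$. This proves (i).

For (ii), suppose first that $V'\not\subset\iota(E)$. Then $V'$ contains a vector $\iota(w)-\gamma$. On the line through $\alpha$ in this direction, $\Psi$ jumps by $h>\dim V'$ at $\alpha$.

Now let $V'=\iota(E')$ with $E'\subset E$ of dimension $e\geq1$. There is a point $\sigma_0\in\sigma_f+E'$ at which $e$ coordinates, independent on $E'$, are integers. Let $A_i$ and $B_j$ be the linear parts on $E'$ of all the coordinates $a_i$ and $b_j$ ($j\le p-h$) that are integers at $\sigma_0$. They span the dual of $E'$. Since $\sigma_f$ is irreducible, none of them is zero and no $A_i$ equals a $B_j$. For general $w\in E'$ and small $\tau>0$,
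\[
0\le\xi(\sigma_0+\tau w,\tau)=\#\{i:0<A_i(w)<1\}-\#\{j:0<B_j(w)<1\}.
\]
Group proportional forms, and write the right side as $\sum_\ell\phi_\ell(\ell(w))$ with pairwise non-proportional forms $\ell$. Each $\phi_\ell$ is an integer-valued step function with compact support. It is nonzero on some interval, because no $A_i$ equals a $B_j$. Moving $w$ far in a general direction of $\ker\ell$ makes all the other terms vanish. Hence $\phi_\ell\ge0$ away from its jumps.

Pick $e$ independent forms $\ell$, and a general $w$ at which their terms are all positive. For small $\tau>0$ we get $\xi(\sigma_0+\tau w,\tau)\ge e$, while $\xi(\sigma_f,\tau)=0$. This proves (ii), and with it the first assertion.

The second assertion rests on a standard equidistribution argument.

\begin{lemma}\label{closure}
Let $\Sigma\subset(\Q/\Z)^k$ be stable under $\Zu$. Its closure in $(\R/\Z)^k$ is a finite union of torsion cosets, and the set of torsion points of the closure is stable under $\Zu$.
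\end{lemma}

\begin{proof}
By Laurent's theorem~\cite{Laurent}, the Zariski closure of $\Sigma$ in $\Gm^k$ is a finite union of translates of subtori by torsion points. It is Galois stable. Let $y_0+S$ be the compact part of one component, with $y_0$ of finite order $N_0$. It suffices to show that $\Sigma$ is dense in $y_0+S$.

By Zariski density there are $y_n\in\Sigma\cap(y_0+S)$ such that the order of $\kappa(y_n-y_0)$ tends to infinity for every nontrivial character $\kappa$ of $S$. For a root of unity $\zeta$, the sum of its conjugates over $\Q(e^{2\pi i/N_0})$ has modulus at most $1$. Their number tends to infinity with the order of $\zeta$. By Weyl's criterion, the orbits of the $y_n$ under $\{\Delta\equiv1\bmod N_0\}$ become equidistributed in $y_0+S$.
\end{proof}

Apply the lemma to the parameter points of all irreducible globally bounded series with given $p$ and $h$. The inequality $\xi\ge0$ passes to every irreducible torsion point of the closure, and to its conjugates. So the cosets obtained are globally bounded families. Those of dimension at least $h-2$ are covered by the first assertion. \qed

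\subsection{Proof of Theorem~\ref{thm1} and of Corollary~\ref{cor}}

A single globally bounded parameter point is a family of dimension $0$, so Theorem~\ref{thm2} covers $h\le2$.

Call a primitive globally bounded type of height three \emph{good} if some presentation $(\alpha,\gamma)$ and some plane $V$ satisfy (i) and (ii). The dilates have presentations $(\alpha,g\gamma)$, for which the same plane works. So it suffices to show that all but finitely many of these primitive types are good. This is an analogue of the theorem of Nill and Ziegler on projections of hollow lattice polytopes~\cite{NZ}.

By Lemma~\ref{length} in the Appendix, we can choose presentations of all these types with $m$ bounded. Fix $m$. Apply Lemma~\ref{closure} to the torsion points of all the circles $\Delta\alpha+\R\gamma$ modulo $\Z^m$. We obtain finitely many torsion cosets, and each circle lies in one of them. By (\ref{xiPsi}), $|\Psi|\le3/2$ at the regular points of these cosets and of their conjugates.

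Lift one coset to an affine subspace $F\subset\R^m_0$, with direction $E$. Consider the types whose circle lies in this coset. Changing $\alpha$ by an integer vector, we may assume $\alpha+\R\gamma\subset F$. There are two cases.

\medskip
\emph{Case 1: on $F$ we have $\Psi=\Psi_0\circ\ell$ for a linear form $\ell$.} Then
\[
\xi_1(\tau)=3/2+\Psi_0(\ell(\alpha)-\tau\ell(\gamma)),
\]
and $\Psi_0$ is a nonconstant periodic step function. Scale $\ell$ so that its least period is $1$. The type $\mu$ records the jumps of $\xi_1$. As $\mu$ is primitive, $\ell(\gamma)=\pm1$. As $\mu(0)\ne0$, the number $\ell(\alpha)$ is one of the finitely many jump points of $\Psi_0$ modulo $1$. So only finitely many types occur.

\medskip
\emph{Case 2: $\Psi$ is not of this form.} We show that every type on $F$ is good. The function $\Psi$ is nonconstant along $\gamma$. So there is a hyperplane $H=\{y_i=\text{an integer}\}$ of $F$, with $\gamma_i\ne0$, across which $\Psi$ jumps. The jump is the same at all points of $H$ lying on no other hyperplane $\{y_j=\text{an integer}\}$ of $F$.

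By assumption $\Psi$ is not a function of $y_i$ alone, and $y_i$ takes every value on $\alpha+\R\gamma$. So there are a regular point $y$ on this line and a vector $v\in E$ with
\[
v_i=0,\qquad y+v\ \text{regular},\qquad\Psi(y+v)\neq\Psi(y).
\]
Perturb $v$, keeping $v_i=0$, so that it is rational and $v_j\ne0$ whenever the form $y_j$ is not a multiple of $y_i$ on $E$. Put $V=\R\gamma\oplus\R v$.

Condition (i) holds because $V\subset E$. Condition (\ref{osc}) holds for $V'=V$ because $\xi_1$ takes the values $0$ and $3$. It holds for $V'=\R v$ by the choice of $v$. Finally, a general point of the line $H\cap(\alpha+V)$ lies on none of the other hyperplanes. So $\Psi$ jumps there in every direction of $V$ other than $\R v$, which gives (\ref{osc}) for the remaining lines $V'$. This proves Theorem~\ref{thm1}. \qed

\medskip
For Corollary~\ref{cor}(a), Theorem~\ref{thm2} covers the heights $1$ and $2$, and all but finitely many parameter points of height $3$. In height $4$ the whole parameter torus is a globally bounded family.

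For (b), rescale $x$, write the series with parameters in $(0,1]$, and cancel equal ones. The result is irreducible, of height three and of type $\sum[c_i;0]-\sum[d_j;0]$. The elements $[k;0]$ with $k\ge1$ form a basis of the $\Zu$-invariant part of $\Z[\Q/\Z]$. So this type determines the ratio, and it is primitive by the gcd condition. Theorem~\ref{thm1} applies. \qed

\section{Series of any height with denominator nine}

For the denominator occurring in (\ref{akm}) there are no exceptions, whatever the height.

\begin{proposition}
Every irreducible globally bounded ${}_pF_{p-1}$ with parameters in $\{1/9,2/9,\dots,1\}$ is the diagonal of a rational function.
\end{proposition}

\begin{proof}
For these parameters, sums of types correspond to Hadamard products. So it suffices to split $\mu$ into globally bounded types of height at most two.

Put $m_k=\mu(k/9)$, $u=-m_3$ and $v=-m_6$. Place the weights $m_k$ on the hexagon $1,2,4,8,7,5$. Christol's criterion says that these six weights are nonnegative, that each of the edges $\{1,2\},\{4,8\},\{7,5\}$ has weight at least $u$, that each other edge has weight at least $v$, and that any four consecutive vertices have weight at least $u+v$. By symmetry assume $u\ge v$.

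If $u\le0$, the series is a Hadamard product of functions $(1-x)^{-a}$. Otherwise we split off a piece and use induction on the height. In each case below, both the piece and the remainder satisfy the criterion.
\begin{itemize}
\item If $v\le0$, lower by one both $u$ and one positive weight on each of the first three edges.
\item If $v\ge1$ and the weights on $\{1,4,7\}$ or on $\{2,8,5\}$ are all positive, lower these three weights, $u$ and $v$ by one.
\item Otherwise two opposite weights vanish, say $m_4=m_5=0$. For $u\ge v\ge0$ the criterion then reads $m_1,m_2\ge v$, \ $m_7,m_8\ge u$, \ $m_1+m_2\ge u+v$. Lower $m_1,m_2,m_7,m_8,u,v$ by one.\qedhere
\end{itemize}
\end{proof}

\section{Conclusion}

We have shown that an irreducible hypergeometric counterexample to Christol's conjecture must have height $h\ge3$, and cannot move in a globally bounded family with more than $h-3$ parameters. In height three this leaves finitely many primitive types, over all orders at once.

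This falls short of the conjecture for all hypergeometric series. We have not determined the set $\mathcal E$, and we cannot show that it may be taken empty: for an isolated type our construction stops at a Hodge structure of weight two. We have not treated reducible equations. Finally, the abelian schemes are obtained by transcendental means, so the proof gives no explicit rational function. It would be interesting to find one for (\ref{ex1}).

\appendix
\section{Bounding the number of Gamma factors}

For factorial ratios the following lemma is due to Bell and Bober~\cite{BB}; see also~\cite{Sound}. The induction on the largest prime is modelled on Loxton's treatment of cyclotomic integers~\cite{Loxton}.

\begin{lemma}\label{length}
A globally bounded type of height $h$ is a sum of at most $C(h)$ terms $[k;a]$, where $C(h)$ depends only on $h$.
\end{lemma}

\begin{proof}
Up to sign, the nonzero terms $[k;a]$ are the indicator functions of the cosets of finite subgroups of $\Q/\Z$. Call \emph{length} of $\mu\in\Z[\Q/\Z]$ the least number of terms needed to write it. Put $\hat\mu(k)=\sum_c\mu(c)e^{2\pi ikc}$ and
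\[
\|\mu\|^2=\frac6{\pi^2}\sum_{k\ge1}\frac1{k^2}\int_{\Zu}|\hat\mu(\Delta k)|^2\,d\Delta,
\]
where $d\Delta$ is the Haar probability measure. For a globally bounded type, $\xi_\Delta$ has variance at most $h^2/4$, and Parseval's identity gives $\|\mu\|^2\le3h^2$. So it suffices to bound the length in terms of the norm.

\emph{Nonzero elements have $\|\mu\|^2>1/2$.} The series
\[
\prod_c(1-e^{2\pi ic}t)^{\mu(c)}=\exp\Bigl(-\sum_{k\geq1}\hat\mu(k)t^k/k\Bigr)
\]
has algebraic integer coefficients. So the first nonzero $\hat\mu(k)/k$ is an algebraic integer, and the mean square modulus of its conjugates is at least $1$.

\emph{Removing one prime.} We have $\|\mu\|^2=\int_{\widehat\Z}|\hat\mu|^2$ for a product measure, whose factor at the prime $\ell$ spreads the mass $(1-\ell^{-2})\ell^{-2j}$ uniformly on $\ell^j\Z_\ell^\times$. Let $N$ be a common denominator of the support of $\mu$, and $N'$ its part prime to $\ell$. View $\mu$ as a function from $\Q_\ell/\Z_\ell$ to the Euclidean lattice $M=\Z[\frac1{N'}\Z/\Z]$.

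Call \emph{ball} a coset $B$ of a finite subgroup of $\Q_\ell/\Z_\ell$. Let $B^+$ be the next larger ball containing $B$, and $\bar\mu(B)$ the mean of $\mu$ on $B$. The difference between the means on balls of sizes $\ell^j$ and $\ell^{j+1}$ is the part of $\mu$ with frequencies in $\ell^j\Z_\ell^\times$. So Plancherel's formula gives
\[
\|\mu\|^2=(1+1/\ell)\sum_B\delta(B)^2,\qquad\delta(B)=\|\bar\mu(B)-\bar\mu(B^+)\|.
\]
Let $\nu(B)$ be a point of $M$ nearest to $\bar\mu(B)$, and $r(B)$ its distance from $\bar\mu(B)$. Then $r$ is square summable and vanishes on one-point balls, and $\nu(B)=0$ for almost all $B$. By telescoping,
\begin{equation}\label{balls}
\mu=\sum_B1_B\otimes\mu_B,\qquad\mu_B=\nu(B)-\nu(B^+)\in M.
\end{equation}
Sum the squares of the inequalities $r(B^+)\le r(B)+\delta(B)$. Each ball with more than one point occurs $\ell$ times as $B^+$, so $\sqrt\ell\,\|r\|_2\le\|r\|_2+\|\delta\|_2$. Therefore
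\begin{equation}\label{seven}
\Bigl(\sum_B\|\mu_B\|^2\Bigr)^{1/2}\le\|\delta\|_2+(1+\sqrt\ell)\|r\|_2\le\frac{2\sqrt\ell}{\sqrt\ell-1}\,\|\delta\|_2\le7\|\mu\|.
\end{equation}

The description of the measure also gives $\|1_B\|=1$, and $|\langle1_B,1_{B'}\rangle|\le1/\ell$ for $B\ne B'$. Indeed, for sizes $\ell^j<\ell^{j'}$ the modulus is at most $\ell^{j-j'}$, and for equal sizes the product is $-\ell^{1-2i}$ with $i\ge1$. So if (\ref{balls}) has $k$ nonzero terms, then
\begin{equation}\label{orth}
\|\mu\|^2\ge(1-k/\ell)\sum_B\|\mu_B\|^2.
\end{equation}

\emph{Induction.} We bound the length on $\{\|\mu\|^2\le X\}$, assuming a bound for $X-1/4$. For $X\le1/2$ there is only $\mu=0$. Let $\ell$ be the largest prime factor of $N$. By (\ref{seven}) we have $k\le98X$. By (\ref{orth}) there is an $\ell_0=\ell_0(X)$ such that $\sum\|\mu_B\|^2\le X+1/4$ whenever $\ell>\ell_0$.

If $\ell>\ell_0$ and $k\ge2$, each $\mu_B$ has $\|\mu_B\|^2\le X-1/4$, and the induction hypothesis bounds the length of $\mu$. If $\ell>\ell_0$ and $k=1$, the only nonzero $\mu_B$ has the same norm as $\mu$, at least the same length, and fewer primes. We replace $\mu$ by it and repeat. Finally, if no prime factor of $N$ exceeds $\ell_0$, we apply (\ref{balls}) and (\ref{seven}) to each prime in turn. This writes $\mu$ as an integer combination of indicator functions of cosets, with coefficients whose squares add up to at most $49^{\ell_0}X$.
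\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AKM} Y. Abdelaziz, C. Koutschan, J-M. Maillard, \emph{On Christol's conjecture}, J. Phys. A 53 (2020), 205201; arXiv:1912.10259.

\bibitem{Abd} A. Abdelraouf, \emph{Hypergeometric motives from toric hypersurfaces}, arXiv:2509.17624.

\bibitem{AS} A. Adolphson, S. Sperber, \emph{On the integrality of factorial ratios and mirror maps}, arXiv:1802.08348.

\bibitem{Andre} Y. Andr\'e, \emph{G-functions and geometry}, Vieweg, 1989.

\bibitem{Bat} V. Batyrev, \emph{Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori}, Duke Math. J. 69 (1993), 349--409.

\bibitem{BB} J. Bell, J. Bober, \emph{Bounded step functions and factorial ratio sequences}, arXiv:0710.3459.

\bibitem{BH} F. Beukers, G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989), 325--354.

\bibitem{Big} A. Bostan, S. Boukraa, G. Christol, S. Hassani, J-M. Maillard, \emph{Ising $n$-fold integrals as diagonals of rational functions and integrality of series expansions: integrality versus modularity}, arXiv:1211.6031.

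\bibitem{BCR} A. Bostan, X. Caruso, J. Roques, \emph{Algebraic solutions of linear differential equations: an arithmetic approach}, arXiv:2304.05061.

\bibitem{BY} A. Bostan, S. Yurkevich, \emph{On a class of hypergeometric diagonals}, Proc. Amer. Math. Soc. 150 (2022), 1071--1087.

\bibitem{Chr87} G. Christol, \emph{Fonctions hyperg\'eom\'etriques born\'ees}, Groupe de travail d'analyse ultram\'etrique 14 (1986--1987), expos\'e 8.

\bibitem{Chr90} G. Christol, \emph{Globally bounded solutions of differential equations}, Lecture Notes in Math. 1434 (1990), 45--64.

\bibitem{HodgeII} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{DelHC} P. Deligne, \emph{Hodge cycles on abelian varieties}, Lecture Notes in Math. 900 (1982), 9--100.

\bibitem{DL} J. Denef, L. Lipshitz, \emph{Algebraic power series and diagonals}, J. Number Theory 26 (1987), 46--67.

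\bibitem{FK} J. Franecki, M. Kapranov, \emph{The Gauss map and a noncompact Riemann--Roch formula for constructible sheaves on semiabelian varieties}, Duke Math. J. 104 (2000), 171--180.

\bibitem{GL} O. Gabber, F. Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996), 501--606.

\bibitem{HKM} A. Harder, J. Kramer-Miller, \emph{The diagonal and Hadamard grade of hypergeometric functions}, arXiv:2504.10354.

\bibitem{KatzMon} N. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970), 175--232.

\bibitem{Katz} N. Katz, \emph{Exponential sums and differential equations}, Princeton University Press, 1990.

\bibitem{Laurent} M. Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984), 299--327.

\bibitem{LMW} Y. Liu, L. Maxim, B. Wang, \emph{Perverse sheaves on semi-abelian varieties}, Selecta Math. 27 (2021).

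\bibitem{LS} F. Loeser, C. Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. 66 (1991), 458--503.

\bibitem{Loxton} J. Loxton, \emph{On the maximum modulus of cyclotomic integers}, Acta Arith. 22 (1972), 69--85.

\bibitem{NZ} B. Nill, G. Ziegler, \emph{Projecting lattice polytopes without interior lattice points}, Math. Oper. Res. 36 (2011), 462--467.

\bibitem{RV} F. Rodriguez Villegas, \emph{Mixed Hodge numbers and factorial ratios}, arXiv:1907.02722.

\bibitem{Saito} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990), 221--333.

\bibitem{Sound} K. Soundararajan, \emph{Integral factorial ratios}, arXiv:1901.05133.

\bibitem{Steenbrink} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976), 229--257.

\end{thebibliography}
\end{document}
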